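\documentclass[12pt,a4pa]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{defi}{Definition}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\bM}{\mathbf{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\centerline{\LARGE\bf On the number of channel uses}
\bigskip
\centerline{\LARGE\bf needed to reach the depolarizing threshold}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the coherent information does not reach the noise threshold of the qubit
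depolarizing channel at any finite block length. That is, for every $n$ there is a qubit
depolarizing channel of positive quantum capacity whose first $n$ tensor powers have zero
coherent information. The same happens, in every dimension, along any continuous path of
channels with positive definite Choi matrices that leads from positive to zero capacity.
This answers a question of Cubitt \emph{et al.} in the smallest possible dimension.
The result follows from a positivity criterion: a channel with positive definite Choi matrix
has positive capacity as soon as a mixed state has \emph{nonnegative} coherent information.
We also show that the hashing threshold is exceeded for every qubit Pauli channel
other than complete dephasing.

\medskip\noindent
{\bf Keywords:} quantum capacity, depolarizing channel, superadditivity, Bregman divergence.\\
{\it Mathematics subject classification (2020): 81P47, 81P17, 15A45}
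\end{abstract}

\section{Introduction}

The first question about a noisy quantum channel is whether it can carry quantum information
at a positive rate. By the coding theorem of Lloyd, Shor and Devetak \cite{Ll,Sh,De}, the
answer is yes exactly when some state has positive coherent information for some number $n$
of channel uses. The basic example is the qubit depolarizing channel with error probability $p$.
A single use detects its capacity for $p$ below the hashing point $0.1893$, and the capacity
vanishes for $p\ge 1/4$ \cite{Br}. Shor and Smolin discovered that several uses detect more than
one does \cite{SS96,DSS}. Since then the lower bound on the threshold has been raised repeatedly
by larger codes \cite{SS07,FW}. In 2026 Agarwal \emph{et al.} reached $0.1940$ with
permutation-invariant states \cite{Ag}, Krohn-Grimberghe gave a certified bound \cite{KG}, and
Ahmed \emph{et al.} went further by optimizing in a bosonic limit \cite{Ah}.
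These constructions do not tell whether the process stops, that is, whether the best input on
some fixed number of uses already gives the true threshold.

The closest earlier result is due to Cubitt, Elkouss, Matthews, Ozols, P\'erez-Garc\'ia and
Strelchuk \cite{Cu}. For every $n$ they constructed a channel of positive capacity which has zero
coherent information on $n$ uses. The dimension of their channels grows with $n$, and they left
open whether it can be kept bounded.

In this paper we show that the process never stops. Dimension two suffices, and the
depolarizing channel itself is an example (Theorem \ref{depol}). No special construction is
needed: the phenomenon occurs next to every boundary point of the set of zero-capacity channels
at which the Choi matrix is invertible (Theorem \ref{nbhd}). We do not determine the value of
the threshold, and our argument gives no numerical improvement of the bounds quoted above.

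The starting point is the method of Pitrik and Virosztek \cite{PV}. They wrote the Bregman
divergence of matrices as a double integral of quadratic forms in the left and right
multiplication operators, and derived its joint convexity from the convexity of
$(x,T)\mapsto\langle x,T^{-1}x\rangle$. We use their representation for the relative entropy, and
concentrate the inner integral at an endpoint by attaching an almost pure qubit. For a channel
with invertible Choi matrix the endpoint form strictly decreases on the way to the receiver,
but is preserved on the way to the environment. This difference becomes a gain of coherent
information if the qubit is sent through an erasure channel of erasure probability $1/2$.
The new observation is that a channel at a finite-block threshold can supply this erasure channel
by itself, because its information density has mean zero and positive variance.

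Several ingredients have a history. Activation by erasure channels goes back to Smith and Yard
\cite{SY}. The use of a logarithmic singularity of the entropy is due to Leung and Watrous
\cite{LW} and Siddhu \cite{Si}, and it was combined with erasure channels in \cite{LLSSS}.
Hessians of the relative entropy at the two outputs were recently compared by Zhu and Wang
\cite{ZW}, in order to prove that a capacity vanishes. Our Lemma \ref{half} is a special case of
second-order achievability \cite{BDL,TBR}. We prove it directly, with the Gaussian random codes
of Hayden, Shor and Winter \cite{HSW}.

All spaces are finite dimensional and logarithms are natural. We write $\bM_n$ for the
$n\times n$ complex matrices, $\langle X,Y\rangle=\tr X^*Y$, and $\|\cdot\|_1,\|\cdot\|_2$ for the
trace and Hilbert--Schmidt norms. The operators of left and right multiplication by $\sigma$ are
$L_\sigma$ and $R_\sigma$. The von Neumann entropy is $S$, the relative entropy is
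$D(\cdot\|\cdot)$, and the mutual information is $I(A:B)=S(A)+S(B)-S(AB)$.
A state is called \emph{mixed} if its rank is at least two.

\subsection{Definitions and basic properties}

Let $\cN:\bM_a\to\bM_b$ be a channel with linearly independent Kraus operators
$K_1,\dots,K_r$, and let $U=\sum_kK_k\otimes\ket k$ be the corresponding isometry into the
output $B$ and the environment $E$. For $X\in\bM_a$ we put
$$
X_B=\cN(X),\qquad X_E=\tr_B UXU^*=\big[\tr K_kXK_l^*\big]_{k,l=1}^r .
$$
If $\rho>0$, then $\rho_E>0$. We may also assume that $\rho_B>0$, by discarding the part of the
output space which is never reached.

\begin{defi}
The coherent information of a state $\rho$, and that of the channel, are
$$
I_c(\rho,\cN)=S(\rho_B)-S(\rho_E),\qquad I_c(\cN)=\max_\rho I_c(\rho,\cN).
$$
The channel has \emph{full rank} if its Choi matrix $\sum_{i,j}\cN(\ket i\bra j)\otimes\ket i\bra j$
is positive definite, or equivalently if $r=ab$.
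\end{defi}

The coding theorem \cite{Ll,Sh,De} states that the quantum capacity is
\begin{equation}\label{lsd}
Q(\cN)=\sup_{n}\frac1n I_c(\cN^{\otimes n}).
\end{equation}
If $R$ purifies the input, then $I_c(\rho,\cN)=S(B)-S(RB)$. Hence $I_c(\rho,\cN)$ is jointly
continuous. By strong subadditivity it is convex in $\cN$, and it does not increase when $\cN$ is
followed by another channel. It vanishes on pure states, so $I_c(\cN^{\otimes n})$ is nonnegative
and nondecreasing in $n$. By (\ref{lsd}), the channels with $Q>0$ form an open set.

For $\rho>0$, let $h$ be the random outcome of measuring the observable
\begin{equation}\label{dens}
I_B\otimes\log\rho_E-\log\rho_B\otimes I_E
\end{equation}
in the state $U\rho U^*$. We call $h$ the \emph{information density}. Its mean is $I_c(\rho,\cN)$.

The relative entropy of states is the Bregman divergence of $f(x)=x\log x$. For this function,
Lemmas 1 and 2 of \cite{PV} say that for positive definite states $\omega,\sigma$
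\begin{equation}\label{breg}
D(\omega\|\sigma)=\int_0^1\!\!\int_0^1(1-s)
\big\langle Z,\big(tL_{\sigma+sZ}+(1-t)R_{\sigma+sZ}\big)^{-1}Z\big\rangle\,dt\,ds,
\qquad Z=\omega-\sigma .
\end{equation}
The quadratic form at the endpoint $t=1$ will be denoted by
$$
\chi(X|\rho)=\langle X,L_\rho^{-1}X\rangle=\tr X\rho^{-1}X\qquad(X=X^*).
$$
It can be read off from a mutual information. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli
matrices, and let $\tau_\delta=\mathrm{diag}(1-\delta,\delta)$ be a state of a qubit $V$.

\begin{lemma}\label{endpoint}
Let $\rho>0$ be a state of a system $A$, and let $X$ be self-adjoint and traceless.
For $0<\delta<1$ and small $\eps$ consider the state
\begin{equation}\label{omega}
\omega_{\delta,\eps}=\rho\otimes\tau_\delta+\eps X\otimes\sigma_1 .
\end{equation}
Its mutual information satisfies
$$
\lim_{\delta\to0}\frac1{\log(1/\delta)}\lim_{\eps\to0}\frac{I(A:V)}{\eps^2}=\chi(X|\rho).
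$$
\end{lemma}

\begin{proof}
The marginals of (\ref{omega}) are $\rho$ and $\tau_\delta$, so
$I(A:V)=D(\omega_{\delta,\eps}\|\rho\otimes\tau_\delta)$. Apply (\ref{breg}) in an eigenbasis of
$\rho$, with eigenvalues $r_i$. The $s$-integral contributes a factor $1/2$ in the limit, and the two
off-diagonal blocks of $X\otimes\sigma_1$ contribute equally. Hence
$$
\lim_{\eps\to0}\frac{I(A:V)}{\eps^2}
=\sum_{i,j}|X_{ij}|^2\int_0^1\frac{dt}{t(1-\delta)r_i+(1-t)\delta r_j}.
$$
For small $\delta$ the last integral equals
$$
\frac{\log((1-\delta)r_i)-\log(\delta r_j)}{(1-\delta)r_i-\delta r_j}
=\frac{\log(1/\delta)}{r_i}+O(1),
$$
and $\sum_{i,j}|X_{ij}|^2/r_i=\chi(X|\rho)$.
\end{proof}

\section{A criterion for positive capacity}

Formula (\ref{lsd}) certifies positive capacity from a state of strictly positive coherent
information. The next theorem covers the borderline case.

\begin{thm}\label{crit}
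Let $\cN:\bM_a\to\bM_b$ be a channel and let $\rho>0$ be a state. Assume the following.
\begin{enumerate}[(A)]
\item $I_c(\rho,\cN)\ge0$.
\item The information density $h$ is not constant.
\item There is a traceless self-adjoint $X$ with $\chi(X_E|\rho_E)>\chi(X_B|\rho_B)$.
\end{enumerate}
Then $Q(\cN)>0$.
\end{thm}

\begin{remark}
Condition (C) forces $a\ge2$, and it cannot be dropped. The qubit erasure channel
$$
\cE_q:\bM_2\to\bM_2\oplus\C,\qquad \cE_q(Y)=qY\oplus(1-q)\tr Y,
$$
with $q=1/2$ and $\rho=I/2$ satisfies (A) and (B), and its capacity is zero.
\end{remark}

We prove two lemmas. The first shows that $\cE_{1/2}$ helps $\cN$. The second will allow us
to simulate $\cE_{1/2}$ by many copies of $\cN$.

\begin{lemma}\label{gain}
If (A) and (C) hold, then there is a state $\omega$ on $\C^a\otimes\C^2$ such that
$I_c(\omega,\cN\otimes\cE_q)>0$ for all $q\ge1/2$.
\end{lemma}

\begin{proof}
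Take $\omega=\omega_{\delta,\eps}$ from (\ref{omega}) and apply $U$ to its first factor.
The resulting states of $BV$ and $EV$ are again of the form (\ref{omega}), with $(\rho,X)$ replaced
by $(\rho_B,X_B)$ and $(\rho_E,X_E)$. By (C) and Lemma \ref{endpoint}, we can choose first $\delta$
and then $\eps$ so small that
$$
I(E:V)>I(B:V).
$$
If $R$ purifies $\omega$, then the state of $RBEV$ is pure. The output of $\cE_{1/2}$ records whether
$V$ was erased, and the entropy of this record cancels. Therefore
\begin{align*}
I_c(\omega,\cN\otimes\cE_{1/2})
&=\tfrac12\big(S(BV)-S(E)\big)+\tfrac12\big(S(B)-S(EV)\big)\\
&=I_c(\rho,\cN)+\tfrac12\big(I(E:V)-I(B:V)\big)>0 .
\end{align*}
For $q\ge1/2$ the channel $\cE_{1/2}$ is obtained from $\cE_q$ by further erasure, so the coherent
information with $\cE_q$ is at least as large.
\end{proof}

The \emph{entanglement fidelity} of a channel $\mathcal T:\bM_N\to\bM_N$ is
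$\bra\Omega(\id\otimes\mathcal T)(\ket\Omega\bra\Omega)\ket\Omega$, where
$\Omega=N^{-1/2}\sum_i\ket i\otimes\ket i$.

\begin{lemma}\label{half}
Assume (A), (B) and $a\ge2$. For every integer $N\ge2$ and every $\eta>0$ there are an integer $m$,
an isometry $J:\C^N\to(\C^a)^{\otimes m}$ and a channel $\mathcal R:\bM_b^{\otimes m}\to\bM_N$ such that
$$
\mathcal T(Y)=\mathcal R\big(\cN^{\otimes m}(JYJ^*)\big)
$$
has entanglement fidelity at least $1/2-\eta$.
\end{lemma}

\begin{proof}
We fix $N$ and let $m\to\infty$. Write $\cH_B,\cH_E$ for the output and the environment of $m$ uses,
and put
$$
U_m=U^{\otimes m},\qquad \Theta=U_m\rho^{\otimes m}U_m^*,\qquad \ell=m^{1/4}.
$$

\emph{Step 1: a part of weight one half.}
For $k=0,1,\dots$ let $P_k$ be the spectral projection of $\rho_B^{\otimes m}$ for the interval
$(e^{-k-1},e^{-k}]$. As $\rho_B>0$, only the indices $k\le cm$ are needed for
$\sum_kP_k=I$, where $c$ does not depend on $m$. Let $Q_k$ be the spectral projection of
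$\rho_E^{\otimes m}$ for $[e^{\ell-k},\infty)$. Set
$$
\Theta_k=(P_k\otimes Q_k)\Theta(P_k\otimes Q_k),\qquad w_k=\tr\Theta_k .
$$
Then
\begin{equation}\label{sizes}
\operatorname{rank}Q_k\le e^{k-\ell},\qquad
\tr_E\Theta_k\le P_k\rho_B^{\otimes m}P_k\le e^{-k}I .
\end{equation}
Measure $\rho_B^{\otimes m}$ on $\cH_B$ and $\rho_E^{\otimes m}$ on $\cH_E$ in the state $\Theta$, with
outcomes $x$ and $y$. Then $\log y-\log x$ is distributed as a sum of $m$ independent copies $h_i$
of $h$. If this sum is at least $\ell+1$ and $x\in(e^{-k-1},e^{-k}]$, then $y\ge e^{\ell-k}$. Thus
$$
\sum_kw_k\ge\operatorname{Prob}(h_1+\dots+h_m\ge m^{1/4}+1).
$$
By (A), (B) and the central limit theorem,
\begin{equation}\label{clt}
\liminf_{m\to\infty}\sum_kw_k\ge\frac12 .
\end{equation}

\emph{Step 2: the encoder.}
Let $g_1,\dots,g_N$ be independent, centered, circularly symmetric complex Gaussian vectors with
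covariance $\rho^{\otimes m}$, and let $\Gamma$ be the matrix with these columns. For $a^m\ge N$ write
$\Gamma=J|\Gamma|$ with an isometry $J$. Define two vectors in $\C^N\otimes\cH_B\otimes\cH_E$ by
$$
\gamma=\frac1{\sqrt N}\sum_i\ket i\otimes U_mg_i,\qquad
\gamma_J=\frac1{\sqrt N}\sum_i\ket i\otimes U_mJ\ket i .
$$
We have $\Ex|\langle g_i,g_j\rangle-\delta_{ij}|^2=(\tr\rho^2)^m$ for all $i,j$, and
$\|\Gamma-J\|_2=\||\Gamma|-I\|_2\le\|\Gamma^*\Gamma-I\|_2$. Hence
\begin{equation}\label{polar}
\Ex\|\gamma-\gamma_J\|^2\le N(\tr\rho^2)^m ,
\end{equation}
which tends to zero because $\rho$ is mixed.

Let $\gamma_k=(I\otimes P_k\otimes Q_k)\gamma$ and $\xi_k=\tr_B\ket{\gamma_k}\bra{\gamma_k}$. For a fixed $k$
the vectors $u_i=(P_k\otimes Q_k)U_mg_i$ are independent Gaussians with covariance $\Theta_k$, and
$$
\xi_k=\frac1N\sum_{i,j}\ket i\bra j\otimes\tr_B\ket{u_i}\bra{u_j},\qquad
\bar\xi_k:=\Ex\,\xi_k=\frac IN\otimes\tr_B\Theta_k .
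$$
Wick's formula gives, both for $i=j$ and for $i\ne j$,
$$
\Ex\big\|\tr_B\ket{u_i}\bra{u_j}-\delta_{ij}\tr_B\Theta_k\big\|_2^2=\tr\big[(\tr_E\Theta_k)^2\big].
$$
So $\Ex\|\xi_k-\bar\xi_k\|_2^2\le e^{-k}$ by (\ref{sizes}). Both $\xi_k$ and $\bar\xi_k$ are supported on
$\C^N\otimes\operatorname{ran}Q_k$, whose dimension is at most $Ne^{k-\ell}$. The Cauchy--Schwarz
inequality yields
\begin{equation}\label{dec}
\Ex\sum_k\|\xi_k-\bar\xi_k\|_1\le(cm+1)\sqrt N\,e^{-\ell/2}.
\end{equation}
By (\ref{polar}) and (\ref{dec}) we can fix a realization of $\Gamma$ for which
\begin{equation}\label{real}
\|\gamma-\gamma_J\|^2+\sum_k\|\xi_k-\bar\xi_k\|_1\le\eps_m,\qquad\text{where }\eps_m\to0 .
\end{equation}

\emph{Step 3: the decoder.}
Let $\mathcal F$ be a space of large dimension and let $\zeta_k\in\mathcal F\otimes\cH_E$ purify
$\tr_B\Theta_k$. Then $\|\zeta_k\|^2=w_k$, and $\Omega\otimes\zeta_k$ purifies $\bar\xi_k$. By Uhlmann's
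theorem \cite{Uh} there is an isometry $W_k:\cH_B\to\C^N\otimes\mathcal F$ with
$$
\|W_k\gamma_k-\Omega\otimes\zeta_k\|^2
=\tr\xi_k+\tr\bar\xi_k-2\|\xi_k^{1/2}\bar\xi_k^{1/2}\|_1
\le\|\xi_k^{1/2}-\bar\xi_k^{1/2}\|_2^2\le\|\xi_k-\bar\xi_k\|_1 .
$$
The last step is the Powers--St{\o}rmer inequality \cite{PS}. Define
$$
\mathcal R(Y)=\sum_k\tr_{\mathcal F}W_kP_kYP_kW_k^* .
$$
Let $\Pi=\ket\Omega\bra\Omega\otimes I_{\mathcal F}\otimes I_E$, and consider the seminorm
$$
\phi(v)=\Big(\sum_k\|\Pi W_kP_kv\|^2\Big)^{1/2}\le\|v\| .
$$
The entanglement fidelity of $\mathcal T$ is $\phi(\gamma_J)^2$. The projection $Q_k$ acts on $\cH_E$
only, so $\|\Pi W_kP_k\gamma\|\ge\|\Pi W_k\gamma_k\|$. Moreover, $\Pi$ fixes $\Omega\otimes\zeta_k$.
The triangle inequality and (\ref{real}) now give
$$
\phi(\gamma_J)\ge\phi(\gamma)-\sqrt{\eps_m}\ge\Big(\sum_kw_k\Big)^{1/2}-2\sqrt{\eps_m}.
$$
Together with (\ref{clt}), this proves the lemma.
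\end{proof}

\noindent\emph{Proof of Theorem \ref{crit}:}
Fix the state $\omega$ of Lemma \ref{gain}. For every $N\ge2$ let $\mathcal T_N$ be a channel from
Lemma \ref{half} with entanglement fidelity $F_N\ge1/2-1/N$. Averaging over the Haar measure of the
unitary group preserves the entanglement fidelity and produces a depolarizing channel:
$$
\int W^*\mathcal T_N(WYW^*)W\,dW=q_NY+(1-q_N)(\tr Y)\frac IN,\qquad q_N=\frac{N^2F_N-1}{N^2-1}.
$$
Along a subsequence, $q_N$ converges to some $q\in[1/2,1]$.

Regard $\C^2$ as a subspace of $\C^N$ with projection $P$, and let
$\mathcal P(Y)=PYP\oplus\tr[(I-P)Y]$. Consider the channels
$$
\mathcal S_{N,W}:\bM_2\to\bM_2\oplus\C,\qquad
\mathcal S_{N,W}(Y)=\mathcal P\big(W^*\mathcal T_N(WYW^*)W\big).
$$
Their average over $W$ is
$$
\bar{\mathcal S}_N(Y)=\Big(q_NY+\frac{1-q_N}N(\tr Y)I_2\Big)\oplus(1-q_N)\Big(1-\frac2N\Big)\tr Y ,
$$
and it converges to $\cE_q$ along the subsequence. The input and output spaces of these channels do not
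depend on $N$. So Lemma \ref{gain} and continuity give an $N$ with
$I_c(\omega,\cN\otimes\bar{\mathcal S}_N)>0$. By convexity in the channel, there is a single unitary $W$ with
$$
I_c(\omega,\cN\otimes\mathcal S_{N,W})>0 .
$$
The channel $\mathcal S_{N,W}$ consists of an isometry, then $\cN^{\otimes m}$, then a further channel.
Let $\omega'$ be the image of $\omega$ under this isometry, applied to the qubit. By data processing,
$I_c(\omega',\cN^{\otimes(m+1)})>0$. Hence $Q(\cN)>0$ by (\ref{lsd}).
\hfill$\square$

\subsection{Channels of full rank}

For a channel of full rank, conditions (B) and (C) come for free. Let $\mu>0$ be a lower bound for the
eigenvalues of its Choi matrix. Then the map
\begin{equation}\label{Phi}
\Phi(Y)=\cN(Y)-\mu(\tr Y)I_b
\end{equation}
is completely positive. Let $G$ be the square matrix whose $k$th row lists the entries $(K_k)_{ij}$ of $K_k$.
The matrix $G^*G$ is the complex conjugate of the Choi matrix, and a comparison of entries shows that
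\begin{equation}\label{G}
Y_E=G(I_b\otimes Y)G^*,\qquad G^*G\ge\mu I .
\end{equation}

\begin{thm}\label{full}
Let $\cN$ have full rank. If $I_c(\rho,\cN^{\otimes n})\ge0$ for some $n$ and some mixed state $\rho$,
then $Q(\cN)>0$.
\end{thm}

\begin{proof}
Full rank is inherited by tensor powers and by restrictions to subspaces of the input. Positive capacity
of such a restriction implies $Q(\cN)>0$ by (\ref{lsd}). We may therefore assume that $n=1$, $\rho>0$ and
$a\ge2$. It remains to check (B) and (C).

Let $X\ne0$ be self-adjoint and traceless. Since $G$ is invertible, (\ref{G}) gives
$X_E\rho_E^{-1}X_E=(X\rho^{-1}X)_E$. Taking traces, we get
$$
\chi(X_E|\rho_E)=\chi(X|\rho).
$$
For the receiver we use the Schwarz inequality of Lieb and Ruskai \cite{LR}, which underlies the convexity
of $\langle x,T^{-1}x\rangle$. We have $\Phi(X)=X_B$ and $\Phi(\rho)\le\rho_B$. Applying $\Phi$ to the blocks
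of a positive matrix and increasing the upper left corner shows that
$$
\begin{bmatrix}\rho&X\\X&X\rho^{-1}X\end{bmatrix}\ge0\quad\Longrightarrow\quad
\begin{bmatrix}\rho_B&X_B\\X_B&\Phi(X\rho^{-1}X)\end{bmatrix}\ge0 .
$$
Thus $X_B\rho_B^{-1}X_B\le\Phi(X\rho^{-1}X)$, and
$$
\chi(X_B|\rho_B)\le(1-b\mu)\chi(X|\rho)<\chi(X_E|\rho_E).
$$
This is (C).

Suppose that $h$ is equal to a constant $h_0$. Let $\Psi$ be the pure state of $RBE$ obtained from a
purification of $\rho$ with $\dim R=a$. Then $\Psi$ is an eigenvector of (\ref{dens}) with eigenvalue $h_0$.
The marginal $\rho_{RB}$ has the same rank $ab$ as $\rho_E$, so it is invertible. By the Schmidt
decomposition, $(\log\rho_E)\Psi=(\log\rho_{RB})\Psi$. Therefore the operator
$$
\log\rho_{RB}-I_R\otimes\log\rho_B-h_0I
$$
on $RB$ annihilates $\Psi$. It must be zero, again because $\rho_{RB}$ is invertible. So
$\rho_{RB}=e^{h_0}I_R\otimes\rho_B$, and the trace gives $h_0=-\log a<0$. This contradicts (A), and (B) follows.
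\end{proof}

\section{An application -- the depolarizing threshold}

We wish to apply Theorem \ref{full} to a limit of states with positive coherent information.
The next lemma prevents the limit from being pure. It is a uniform version of the logarithmic
singularity argument of \cite{LW,Si}.

\begin{lemma}\label{pure}
Assume that the Choi matrix of $\cN$ is at least $\mu I$, where $\mu>0$. If $I_c(\rho,\cN)>0$, then the
largest eigenvalue of $\rho$ is at most $1-(\mu/e)^{1/\mu}$.
\end{lemma}

\begin{proof}
Let $1-\delta$ be the largest eigenvalue and $v$ a corresponding unit eigenvector. The state $\rho$ is not
pure, so $\rho=(1-\delta)\psi+\delta\sigma$ with $\delta>0$, $\psi=\ket v\bra v$ and a state $\sigma$ supported
on $v^\perp$. By (\ref{Phi}) we have $\psi_B\ge\mu I$. Since $D(\rho_B\|\psi_B)\ge0$,
\begin{equation}\label{upB}
S(\rho_B)\le-\tr\rho_B\log\psi_B\le(1-\delta)S(\psi_B)+\delta\log(1/\mu).
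\end{equation}
On the other hand,
\begin{equation}\label{lowE}
S(\rho_E)=(1-\delta)\big(S(\psi_E)+D(\psi_E\|\rho_E)\big)+\delta\big(S(\sigma_E)+D(\sigma_E\|\rho_E)\big).
\end{equation}
Let $\Pi$ be the projection onto the kernel of $\psi_E$. By (\ref{G}), the range of $\psi_E$ is
$G(\C^b\otimes v)$. Hence every $u\in\C^b\otimes v^\perp$ satisfies
$$
\|\Pi Gu\|=\min_{u'\in\C^b\otimes v}\|G(u-u')\|\ge\sqrt\mu\,\|u\| .
$$
It follows that $s:=\tr\Pi\sigma_E\ge b\mu\ge\mu$, while $\tr\Pi\rho_E=\delta s$. Monotonicity of the relative
entropy under the measurement $\{\Pi,I-\Pi\}$ gives
$$
D(\sigma_E\|\rho_E)\ge s\log(1/\delta)+(1-s)\log(1-s)\ge\mu\log(1/\delta)-1 .
$$
As $S(\psi_B)=S(\psi_E)$, the relations (\ref{upB}) and (\ref{lowE}) imply
$$
0<I_c(\rho,\cN)\le\delta\big(1+\log(1/\mu)-\mu\log(1/\delta)\big).
$$
Thus $\delta>(\mu/e)^{1/\mu}$.
\end{proof}

\begin{thm}\label{nbhd}
Let $\cN:\bM_a\to\bM_b$ be a channel of full rank with $Q(\cN)=0$. For every $n$ there is a neighbourhood of
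$\cN$ in which all channels $\cM$ satisfy $I_c(\cM^{\otimes n})=0$.
\end{thm}

\begin{proof}
Otherwise there are channels $\cM_j\to\cN$ and states $\rho_j$ with $I_c(\rho_j,\cM_j^{\otimes n})>0$.
For large $j$ the Choi matrices of the channels $\cM_j^{\otimes n}$ have a common lower bound $\mu I$ with $\mu>0$.
By Lemma \ref{pure}, any limit point $\rho$ of the states $\rho_j$ is mixed. By continuity,
$I_c(\rho,\cN^{\otimes n})\ge0$. Theorem \ref{full} gives $Q(\cN)>0$, a contradiction.
\end{proof}

\begin{cor}
Let $\cN_t$, $0\le t\le1$, be a continuous path of channels of full rank with $Q(\cN_0)>0$ and $Q(\cN_1)=0$.
For every $n$ there is a nonempty open interval of parameters $t$ on which
$$
I_c(\cN_t^{\otimes k})=0\quad(k=1,\dots,n)\qquad\text{and}\qquad Q(\cN_t)>0 .
$$
\end{cor}

\begin{proof}
The set $\{t:Q(\cN_t)=0\}$ is closed, so it has a smallest element $t_*>0$. Apply Theorem \ref{nbhd} to
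$\cN_{t_*}$ and take a short interval to the left of $t_*$.
\end{proof}

The depolarizing channel in dimension $d\ge2$ is
$$
\cD_p(Y)=(1-p)Y+\frac p{d^2-1}\sum_{W\ne I}WYW^*,\qquad 0\le p\le1-d^{-2},
$$
where $W$ runs over the $d^2$ Weyl operators. For $d=2$ the operators $W\ne I$ may be taken to be the
Pauli matrices. Define the threshold and the $n$-letter thresholds by
$$
p_*=\sup\{p:Q(\cD_p)>0\},\qquad p_n=\sup\{p:I_c(\cD_p^{\otimes n})>0\}.
$$
By (\ref{lsd}), the sequence $p_n$ is nondecreasing and converges to $p_*$.

\begin{thm}\label{depol}
For every $d\ge2$ and every $n$ we have $p_n<p_*$. For $p_n<p<p_*$, the channel $\cD_p$ has positive quantum
capacity, although $I_c(\cD_p^{\otimes k})=0$ for all $k\le n$.
\end{thm}

\begin{proof}
If $p<p'$, then $\cD_{p'}$ is $\cD_p$ followed by another depolarizing channel. So $Q(\cD_p)$ is nonincreasing.
It is positive at $p=0$ and zero at $p=1-d^{-2}$, where the output is constant. Since $Q>0$ is an open condition,
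$p_*>0$, and $Q(\cD_p)=0$ holds exactly for $p\ge p_*$. The Weyl operators form a basis of $\bM_d$, hence
$\cD_{p_*}$ has full rank. By Theorem \ref{nbhd}, $I_c(\cD_p^{\otimes n})$ vanishes in a neighbourhood of $p_*$,
and it also vanishes for $p\ge p_*$. Thus $p_n<p_*$. The second statement follows from the definitions.
\end{proof}

In particular, the coherent information of the depolarizing channel is superadditive in every dimension.
The Corollary applies in the same way to independent bit and phase flips, and to amplitude damping at
positive temperature, as both families have full rank at interior values of their parameters.

\section{The relation of the hashing bound and the threshold}

Let $\sigma_0=I$, and let $\cN(Y)=\sum_{k=0}^3\pi_k\sigma_kY\sigma_k$ be a qubit Pauli channel, where $\pi$ is a
probability vector with Shannon entropy $H(\pi)$. For $\rho=I/2$ the state $\rho_E$ is diagonal with entries
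$\pi_k$, and we obtain the hashing bound
$$
Q(\cN)\ge I_c(I/2,\cN)=\log2-H(\pi).
$$
Explicit codes transmit beyond the surface $H(\pi)=\log 2$ for many choices of $\pi$ \cite{DSS,SS07,FW}.
Theorem \ref{crit} settles all points of this surface, including those of deficient rank.

\begin{thm}\label{pauli}
A qubit Pauli channel with $H(\pi)=\log2$ has zero capacity if and only if two of the probabilities
$\pi_k$ are equal to $1/2$. Around every other point of this surface the capacity is positive on a
whole neighbourhood.
\end{thm}

\begin{proof}
If at most two probabilities are nonzero, then both are $1/2$. The channel is then a complete dephasing
followed by a unitary, and its capacity is zero. If all four are nonzero, Theorem \ref{full} applies.

Assume that exactly three are nonzero. Unitaries at the input and the output permute the probabilities
arbitrarily, so we may suppose that $\pi_2=0$ and $0<\pi_3\le1/3$. We apply Theorem \ref{crit} with $\rho=I/2$.
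The information density takes the value $\log(2\pi_k)$ with probability $\pi_k$. It is not constant, because
the uniform distribution on three points has entropy $\log3$.

Let $X=\sigma_1/2$. Then $X_B=(1-2\pi_3)X$. The only nonzero entries of $X_E$ are at the positions $(0,1)$ and
$(1,0)$, and they are equal to $\sqrt{\pi_0\pi_1}$. Hence
$$
\chi(X_E|\rho_E)=\pi_0+\pi_1=1-\pi_3>(1-2\pi_3)^2=\chi(X_B|\rho_B).
$$
So (A), (B) and (C) hold, and $Q(\cN)>0$. The last statement follows because $Q>0$ is an open condition.
\end{proof}

\subsection{A consequence for entanglement distillation}

The hashing inequality of Devetak and Winter \cite{DW} states that a bipartite state yields entanglement at
rate at least $S(B)-S(RB)$, with classical communication from $R$ to $B$ only. For invertible states, distillation
remains possible when this bound is zero.

\begin{cor}
If $\rho_{RB}$ is positive definite, $\dim R\ge2$ and $S(B)\ge S(RB)$, then the one-way distillable
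entanglement of $\rho_{RB}$ is positive.
\end{cor}

\begin{proof}
Write $\rho_{RB}=(\id\otimes\cN)(\ket\psi\bra\psi)$, where $\psi$ is a purification of $\rho_R$ on two copies of $R$.
The channel $\cN$ has full rank, so $Q(\cN)>0$ by Theorem \ref{full}. Take $n$ and an input of $\cN^{\otimes n}$ with
positive coherent information. Since $\psi$ has full Schmidt rank, a purification of this input is proportional to
$(M\otimes I)\psi^{\otimes n}$ for some contraction $M$. The holder of $R$ applies the filter $M$ to blocks of $n$
copies and announces where it succeeded. This happens on a positive fraction of the blocks, and the hashing
inequality gives a positive rate on them.
\end{proof}

\begin{thebibliography}{LLSSS23}

\bibitem[AK26]{Ag} A. Agarwal, A. R. Kalra, S. Lee, D. Leung, L. Schaeffer, P. Sinha and G. Smith,
Enhanced quantum capacity thresholds from symmetry, arXiv:2605.09138.

\bibitem[AB26]{Ah} R. G. Ahmed, S. Bhalerao, S. Lee, F. Leditzky, D. Leung, L. Schaeffer and G. Smith,
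A depolarizing choir sings in Gaussian harmony, arXiv:2609.39747.

\bibitem[BDL16]{BDL} S. Beigi, N. Datta and F. Leditzky, Decoding quantum information via the Petz recovery map,
J. Math. Phys. {\bf 57}(2016), 082203.

\bibitem[BR98]{Br} D. Bru{\ss}, D. P. DiVincenzo, A. Ekert, C. A. Fuchs, C. Macchiavello and J. A. Smolin,
Optimal universal and state-dependent quantum cloning, Phys. Rev. A {\bf 57}(1998), 2368--2378.

\bibitem[CE15]{Cu} T. Cubitt, D. Elkouss, W. Matthews, M. Ozols, D. P\'erez-Garc\'ia and S. Strelchuk,
Unbounded number of channel uses may be required to detect quantum capacity, Nat. Commun. {\bf 6}(2015), 6739.

\bibitem[DE05]{De} I. Devetak, The private classical capacity and quantum capacity of a quantum channel,
IEEE Trans. Inform. Theory {\bf 51}(2005), 44--55.

\bibitem[DW05]{DW} I. Devetak and A. Winter, Distillation of secret key and entanglement from quantum states,
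Proc. R. Soc. A {\bf 461}(2005), 207--235.

\bibitem[DSS98]{DSS} D. P. DiVincenzo, P. W. Shor and J. A. Smolin, Quantum-channel capacity of very noisy channels,
Phys. Rev. A {\bf 57}(1998), 830--839.

\bibitem[FW08]{FW} J. Fern and K. B. Whaley, Lower bounds on the nonzero capacity of Pauli channels,
Phys. Rev. A {\bf 78}(2008), 062335.

\bibitem[HSW08]{HSW} P. Hayden, P. W. Shor and A. Winter, Random quantum codes from Gaussian ensembles and an
uncertainty relation, Open Syst. Inf. Dyn. {\bf 15}(2008), 71--89.

\bibitem[KG26]{KG} A. Krohn-Grimberghe, A certified lower bound on the quantum-capacity threshold of the
depolarizing channel, arXiv:2608.15870.

\bibitem[LLSSS23]{LLSSS} F. Leditzky, D. Leung, V. Siddhu, G. Smith and J. A. Smolin, Generic nonadditivity of
quantum capacity in simple channels, Phys. Rev. Lett. {\bf 130}(2023), 200801.

\bibitem[LW17]{LW} D. Leung and J. Watrous, On the complementary quantum capacity of the depolarizing channel,
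Quantum {\bf 1}(2017), 28.

\bibitem[LR74]{LR} E. H. Lieb and M. B. Ruskai, Some operator inequalities of the Schwarz type,
Adv. Math. {\bf 12}(1974), 269--273.

\bibitem[LL97]{Ll} S. Lloyd, Capacity of the noisy quantum channel, Phys. Rev. A {\bf 55}(1997), 1613--1622.

\bibitem[PV15]{PV} J. Pitrik and D. Virosztek, On the joint convexity of the Bregman divergence of matrices,
Lett. Math. Phys. {\bf 105}(2015), 675--692.

\bibitem[PS70]{PS} R. T. Powers and E. St{\o}rmer, Free states of the canonical anticommutation relations,
Commun. Math. Phys. {\bf 16}(1970), 1--33.

\bibitem[SH02]{Sh} P. W. Shor, The quantum channel capacity and coherent information, lecture at the MSRI Workshop on
Quantum Computation, 2002.

\bibitem[SS96]{SS96} P. W. Shor and J. A. Smolin, Quantum error-correcting codes need not completely reveal the error
syndrome, arXiv:quant-ph/9604006.

\bibitem[SI21]{Si} V. Siddhu, Entropic singularities give rise to quantum transmission,
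Nat. Commun. {\bf 12}(2021), 5750.

\bibitem[SS07]{SS07} G. Smith and J. A. Smolin, Degenerate quantum codes for Pauli channels,
Phys. Rev. Lett. {\bf 98}(2007), 030501.

\bibitem[SY08]{SY} G. Smith and J. Yard, Quantum communication with zero-capacity channels,
Science {\bf 321}(2008), 1812--1815.

\bibitem[TBR16]{TBR} M. Tomamichel, M. Berta and J. M. Renes, Quantum coding with finite resources,
Nat. Commun. {\bf 7}(2016), 11419.

\bibitem[UH76]{Uh} A. Uhlmann, The ``transition probability'' in the state space of a $*$-algebra,
Rep. Math. Phys. {\bf 9}(1976), 273--279.

\bibitem[ZW26]{ZW} C. Zhu and X. Wang, Quantum incapacity from observable shadows, arXiv:2607.24693.

\end{thebibliography}
\end{document}
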